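\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{noitemsep}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\NC}{\mathsf{NC}^0}
\newcommand{\QNC}{\mathsf{QNC}^0}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\win}{\operatorname{win}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

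\title{\bfseries The Hidden Linear Function Problem\\ Is Hard for Every Prime Modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the 2D hidden linear function problem of Bravyi, Gosset and K\"onig is not in $\AC[p]$ for any prime $p$. On the $N\times N$ grid, circuits of depth $d$ and size $2^{N^{1/(26d)}}$ solve only a polynomially small fraction of the instances from an explicit distribution, which does not depend on $p$. Thus one family of planar, constant-depth Clifford circuits on qubits outperforms all of these classes at once, with neither advice nor interaction. To this end, we hide the questions of a GHZ game behind a pointer chase, which is harder for polynomials than the parities that make up the answers. A classical solver then yields operators which almost commute in the rank metric, and such operators cannot win the game. As an application, noisy shallow Clifford circuits have an unconditional advantage over $\AC[p]$ for every prime $p$.
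\end{abstract}

\section{Introduction}
\label{sec:intro}

Circuits of constant depth model computations which are massively parallel but very short. They are among the few settings where quantum and classical computers can be compared without conjectures. The comparison is made using \emph{search problems}: an input may have many valid outputs, and a circuit need only produce one of them. The aim is to find a search problem which is solved by quantum circuits that are as simple as possible, and which defeats classical circuits that are as strong as possible.

\paragraph{Shallow quantum circuits} \ \newline
Bravyi, Gosset and K\"onig \cite{BGK18} introduced the \emph{2D hidden linear function problem} (2D HLF). It is solved with certainty by a classically controlled Clifford circuit of constant depth on a planar grid of qubits, and so lies in $\QNC$. They proved that it is not in $\NC$, the class of constant-depth classical circuits of bounded fan-in. Average-case separations followed \cite{CSV21,LG19}. Bene Watts, Kothari, Schaeffer and Tal \cite{WKST19} then showed that 2D HLF is not in $\AC$, where AND and OR gates have unbounded fan-in. Separations by Clifford circuits are especially valuable because they can be made to tolerate noise \cite{BGKT20,CCK23,CKP26}.

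\paragraph{Modular counting} \ \newline
The class $\AC[p]$ extends $\AC$ by gates which count modulo a prime $p$. Random restrictions no longer simplify these circuits. Instead, following Razborov \cite{Raz87} and Smolensky \cite{Smo87}, one approximates them by polynomials of low degree over $\F_p$, and shows by counting dimensions that such polynomials cannot perform the task.

\paragraph{Shallow quantum circuits meet modular counting} \ \newline
Bene Watts et al.\ obtained a separation from $\AC[2]$ by supplying the quantum circuit with a cat state, and asked whether $\QNC$ itself can be separated from $\AC[p]$. Grier and Schaeffer \cite{GS20} separated shallow Clifford circuits from every $\AC[p]$ using a task with two rounds of interaction. Two recent papers \cite{dOH26,UQA26} answer the question of Bene Watts et al. For each prime $p$, they construct a search problem in $\QNC$ which is not in $\AC[p]$. In both, the problem is chosen after the prime. The second paper also obtains a noise-tolerant separation for $p=2$.

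To our knowledge, it has remained open whether 2D HLF, or any other search problem solved by shallow Clifford circuits on qubits, lies outside $\AC[p]$ for an odd prime $p$. The difficulty is a mismatch of characteristics. The output of such a circuit is constrained only through parities of its bits, and the constraints which matter involve many bits. When $p$ is odd, these parities are themselves hard for $\AC[p]$, so the classical circuit cannot even evaluate the conditions which it has to satisfy.

\paragraph{Our contribution} \ \newline
We prove that 2D HLF is not in $\AC[p]$ for any prime $p$ (corollary~\ref{cor:circuits}). More generally, we give a single distribution of instances on which every map of low probabilistic degree, over any field, almost always fails (theorem~\ref{thm:main}). The new case is that of odd $p$. Our proof also covers $p=2$, for which we claim no priority over \cite{dOH26,UQA26}.

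The proof has three ingredients. First, we construct instances whose solutions must win a GHZ game. The question put to each player is the result of a pointer chase, and the answer is a parity of output bits along the path of the pointer. Second, we measure the complexity of a function by the rank of its commutator with a fixed operator. In this measure the question is polynomially harder than any parity as long as the path. Consequently, the answer of one player almost commutes with the operator that changes the question of another. Third, we show that answers with this property cannot win the game.

\paragraph{Structure of paper} \ \newline
In section~\ref{sec:background} we recall the problem and the polynomial method. In section~\ref{sec:networks} we construct the hard instances. In section~\ref{sec:rank} we introduce the commutator measure and prove the main theorem. In section~\ref{sec:applications} we apply it to circuits with modular gates and to noisy quantum circuits. The proofs of the intermediate statements are given in appendix~\ref{app:proofs}.

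\section{Circuits and polynomials}
\label{sec:background}

\subsection{The hidden linear function problem}

\begin{definition}
A \emph{network} is a symmetric matrix $M$ over $\F_2$. We regard its indices as vertices and its nonzero off-diagonal entries as edges. Lifting bits to the integers $0$ and $1$, its quadratic form is
\[
q_M(x)=2\sum_{v<w}M_{vw}x_vx_w+\sum_v M_{vv}x_v \pmod 4 .
\]
A binary vector $z$ \emph{solves} $M$ when $q_M(x)\equiv 2\,z\cdot x \pmod 4$ for all $x\in\ker M$.

In \emph{2D HLF} of side $N$, the input is a network on the vertices of the $N\times N$ grid, all of whose edges are edges of the grid. The task is to output a vector which solves it.
\end{definition}

Since $q_M(x\oplus y)\equiv q_M(x)+q_M(y)+2x^{\mathsf T}My \pmod 4$, the kernel of $M$ is the subspace used in the original definition \cite{BGK18}. The quantum circuit prepares the graph state of $M$, applies a phase gate to each vertex with $M_{vv}=1$, and measures every qubit in the Hadamard basis. Its possible outcomes are exactly the solutions of $M$ \cite{BGK18}.

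\subsection{Probabilistic polynomials}

\begin{definition}
A map $\Phi:\{0,1\}^a\to\{0,1\}^b$ has \emph{probabilistic degree at most $D$, with error $\varepsilon$}, over a field $\K$ when there is a random $b$-tuple of polynomials over $\K$ of degree at most $D$ which, at each input, equals $\Phi$ with probability at least $1-\varepsilon$.
\end{definition}

We need two upper bounds. The first is the standard approximation of circuits.

\begin{theorem}[\cite{Raz87,Smo87}]
\label{thm:RS}
Let $p$ be prime. A map computed by a circuit of depth $d$ with $S$ gates, each of which is AND, OR, NOT or $\mathrm{MOD}_p$ of unbounded fan-in, has probabilistic degree at most $\big((p-1)\lceil\log_2(S/\varepsilon)\rceil\big)^d$, with error $\varepsilon$, over $\F_p$.
\end{theorem}

The second is a special case, up to the constant, of a theorem of Alman and Williams \cite{AW15}. We include a short proof in the appendix.

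\begin{lemma}
\label{lem:parity}
For $0<\varepsilon<1$, the parity of $t$ bits has probabilistic degree at most $\sqrt{2t\ln(2/\varepsilon)}$, with error $\varepsilon$, over every field.
\end{lemma}

\section{Networks over \texorpdfstring{$\F_2$}{F2}}
\label{sec:networks}

In this section we assemble the hard instances from networks with a single port.

\subsection{One-ports and the GHZ game}

\begin{definition}
A \emph{one-port} is a network $M$ with a distinguished vertex $\rho$, its \emph{root}. A \emph{response} is a vector $x$ with $Mx=e_\rho$, and its \emph{impedance} is the bit $u=x_\rho$. Modulo $2$ we have $q_M(x)\equiv x^{\mathsf T}Mx=u$. Hence $q_M(x)\equiv u+2\sigma\pmod 4$ for a unique bit $\sigma$, the \emph{sign} of the response.
\end{definition}

\begin{example}
Take one edge from $\rho$ to a vertex $v$, with $M_{\rho\rho}=0$ and $M_{vv}=u$. The response is given by $x_v=1$ and $x_\rho=u$. Thus the load at the far end is seen as the impedance at the root.
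\end{example}

Recall the game of Greenberger, Horne, Zeilinger and Mermin \cite{GHZ89,Mer90}.

\begin{definition}
Given \emph{questions} $u_1,u_2,u_3\in\{0,1\}$, the \emph{answers} $a_1,a_2,a_3\in\{0,1\}$ \emph{lose} when $u_1+u_2+u_3$ is even and
\[
a_1+a_2+a_3\not\equiv \tfrac12(u_1+u_2+u_3)\pmod 2 .
\]
Otherwise they \emph{win}.
\end{definition}

Any three functions $s_\alpha:\{0,1\}\to\{0,1\}$, used as answers $a_\alpha=s_\alpha(u_\alpha)$, lose on some triple of questions. Indeed, adding the winning conditions for the four even triples gives $0\equiv 1\pmod 2$.

The \emph{star} of three disjoint one-ports is obtained by joining their roots to a new vertex $o$, with $M_{oo}=0$.

\begin{lemma}
\label{lem:star}
Take three one-ports with responses $x_\alpha$, impedances $u_\alpha$ and signs $\sigma_\alpha$, for $\alpha=1,2,3$. Suppose that their star is a direct summand of $M$, and that $z$ solves $M$. Then the answers
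\begin{equation}
\label{eq:answers}
a_1=z\cdot x_1+\sigma_1+z_o,\qquad a_2=z\cdot x_2+\sigma_2,\qquad a_3=z\cdot x_3+\sigma_3 \pmod 2
\end{equation}
win on the questions $u_1,u_2,u_3$.
\end{lemma}

\subsection{Switching networks in the grid}

A \emph{layer} on $W$ rows is the $W\times W$ permutation matrix of a product of disjoint transpositions of adjacent rows. Three columns of the grid suffice to implement a layer, and the response stays close to the one row being followed:

\begin{lemma}
\label{lem:grid}
Let $J_1,\dots,J_\Lambda$ be layers on $W$ rows, let $\psi:\{1,\dots,W\}\to\F_2$, and let $J_\Lambda\cdots J_1e_1=e_r$. There is a one-port in the $W\times(3\Lambda+2)$ grid, rooted at a corner, which has a response of impedance $\psi(r)$ and Hamming weight at most $6\Lambda+4$. Each entry of its matrix is a constant, a fixed entry of some $J_i$, or a fixed value of $\psi$.
\end{lemma}

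\subsection{Pointer chasing}

Fix an integer $h\geq1$. Let $n=2^k$ be the least power of two with $n\geq16h^2$, and put
\[
\Sigma=\F_2^k,\qquad L=n^2+1 .
\]
Thus $k=O(\log h)$ and $L=O(h^4)$ as $h$ grows, and $L$ is odd. Let $\varphi:\Sigma\to\{0,1\}$ be the first coordinate.

\begin{definition}
\label{def:pointer}
A \emph{cell} is a pair $\nu=(i,r)$ with $1\leq i\leq h$ and $r\in\Sigma$. It owns Boolean variables $\xi_{\nu,j,l}$, for $1\leq j\leq k$ and $1\leq l\leq L$. Its \emph{value} $y_\nu\in\Sigma$ has $j$th coordinate $\sum_l\xi_{\nu,j,l}\bmod 2$. Write $\Xi$ for the set of assignments to all of these variables.

The \emph{pointer function} $u:\Xi\to\{0,1\}$ is given by $u=\varphi(r_{h+1})$, where
\[
(r_1,s_1)=(0,0),\qquad (r_{i+1},s_{i+1})=(s_i+y_{(i,r_i)},\,r_i).
\]
\end{definition}

Each step permutes $\Sigma^2$, so it can be implemented by layers:

\begin{proposition}
\label{prop:pointer}
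There is a family of one-ports indexed by $\xi\in\Xi$, in a fixed grid with sides at most $6hkL+2$ and rooted at a corner, such that:
\begin{itemize}
\item each entry of the matrix is a constant, a variable or a negated variable;
\item for each $\xi$ there is a response $x(\xi)$ of impedance $u(\xi)$ and weight at most $12hkL+4$.
\end{itemize}
\end{proposition}

The star of three such one-ports fits in a square of side $17hkL$. To see this, put $o$ at the origin and the first one-port in the quadrant $\{X\geq1,\,Y\geq0\}$, rooted at $(1,0)$. Place the other two by rotating this quadrant through one and two right angles. The three responses, together with $o$, occupy at most
\[
t=49hkL
\]
vertices.

\begin{definition}
\label{def:distribution}
For large $N$, put
\[
h=\lfloor N^{1/6}\rfloor,\qquad \delta=h^{-1/10},\qquad G'=\lceil 2^{12}\ln(2/\delta)\rceil,\qquad G=\lceil 257\,G'/\delta\rceil .
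\]
An instance of $\mathcal D_N$ consists of $G$ disjoint stars, whose $3G$ one-ports are given by independent uniform elements of $\Xi$. All other entries of the matrix are zero.
\end{definition}

The stars fit side by side in the $N\times N$ grid for large $N$, because $17GhkL=O(h^{5.1}\log^2h)$.

\section{Rank and commutators}
\label{sec:rank}

Throughout this section, $\K$ is an infinite field. For a finite set $\Omega$, we identify a function $\Omega\to\K$ with the operator on $\K^\Omega$ which multiplies by it. Probabilities refer to the uniform measure.

\subsection{Normalised rank}

For an operator $T$ on a finite-dimensional space $V$, write $\rk T=\rank T/\dim V$. We use the following facts freely:
\begin{itemize}
\item $\rk(S+T)\leq\rk S+\rk T$ and $\rk(ST)\leq\min(\rk S,\rk T)$;
\item $\rk(S\otimes T)=\rk S\cdot\rk T$;
\item on a direct sum of spaces of equal dimension, $\rk$ is the average over the summands;
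\item $\rk f=\Pr[f\neq0]$ for a function $f$;
\item $\rk[fg,P]\leq\rk[f,P]+\rk[g,P]$, where $[f,P]=fP-Pf$.
\end{itemize}

\subsection{A probe for pointer chasing}

Put $\Gamma=1$ if $\K$ has characteristic $2$, and $\Gamma=\lfloor\sqrt L/(4k)\rfloor$ otherwise. Since $\sqrt L>2^k\geq4k$, in the latter case $\Gamma\geq1$ and $\Gamma\geq\sqrt L/(8k)$. Let
\[
\Omega=\Xi\times\Z/(4\Gamma h)\Z .
\]
The second coordinate is a dummy, and we regard functions on $\Xi$ as functions on $\Omega$ which ignore it. The following is our main technical result.

\begin{proposition}
\label{prop:probe}
There is an operator $P$ on $\K^\Omega$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\rk[u,P]\geq1/8$, where $u$ is the pointer function;
\item $\rk[f,P]\leq K/(\Gamma h)$ for every polynomial $f$ on $\Xi$ of degree at most $K$.
\end{enumerate}
\end{proposition}

\begin{remark}
Outside characteristic $2$, the scale $\Gamma h$ is $h\sqrt L$ up to logarithmic factors. A parity along the path of the pointer has probabilistic degree about $\sqrt{hL}$. The ratio $\sqrt h$ between the two is the source of the lower bound.
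\end{remark}

Write $E_v=\ind[u=v]$. Then $[u,P]=E_1PE_0-E_0PE_1$. We may therefore fix $v\in\{0,1\}$ such that
\begin{equation}
\label{eq:T}
T=E_v\,P\,E_{1-v}\qquad\text{satisfies}\qquad \rk T\geq1/16 .
\end{equation}
The operator $T$ carries functions supported on one question to functions supported on the other.

\subsection{Games with almost commuting answers}

We now take one copy of $\Omega$, called a \emph{block}, for each player. A subscript on $u$, $P$ or $T$ indicates the block on which it acts. The answers may depend on all of the blocks. In place of the usual ban on communication, we ask that they almost commute with the probes of the other players.

\begin{lemma}
\label{lem:game}
Let $\Omega_0$ be a nonempty finite set, and let $a_1,a_2,a_3,w:\Omega^3\times\Omega_0\to\{0,1\}$. Suppose that $\rk[a_\alpha,P_\beta]\leq\eta$ for all $\alpha\neq\beta$, and that $\rk[w,P_\beta]\leq\eta'$ for all $\beta$. Then
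\[
\rk(T_1T_2T_3\,w)\leq64\big(\Pr[\,w=1\text{ and the answers lose}\,]+12\eta+3\eta'\big).
\]
\end{lemma}

Taking $w=1$ shows that the answers lose with probability bounded away from zero once $\eta$ is small. The function $w$ lets us amplify this by playing many games at once.

\begin{lemma}
\label{lem:repetition}
Take $\delta$, $G'$ and $G$ as in definition~\ref{def:distribution}. Consider $G$ games on $\Omega^{3G}$, with questions $u_{c,\alpha}$ and answers $a_{c,\alpha}:\Omega^{3G}\to\{0,1\}$. Let $\win_c$ be the indicator of winning game $c$. Suppose that
\[
\rk[a_{c,\alpha},P_{c,\beta}]\leq\eta\quad(\alpha\neq\beta),\qquad
\rk[\win_c,P_{c',\beta}]\leq\eta\quad(c\neq c'),
\]
where $\eta\leq\delta/(3840\,GG')$. Then all $G$ games are won with probability less than $\delta$.
\end{lemma}

\subsection{The lower bound}

\begin{theorem}
\label{thm:main}
For all sufficiently large $N$, the following holds over every field. Let $\Phi$ be a map from instances of 2D HLF of side $N$ to $\{0,1\}^{N^2}$, of probabilistic degree at most $N^{1/25}$ with error $1/N$. Then
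\[
\Pr_{M\sim\mathcal D_N}[\,\Phi(M)\text{ solves }M\,]<N^{-1/61}.
\]
\end{theorem}

\begin{proof}
Extending the field, we may assume that it is infinite. Put $D=N^{1/25}$. Each point of $\Omega^{3G}$ determines an instance $M$, and the uniform measure induces $\mathcal D_N$. Let $z=\Phi(M)$, and define the answers for each star by equation~\eqref{eq:answers}. By lemma~\ref{lem:star}, if $z$ solves $M$ then all $G$ games are won.

Let $F$ and $P_*$ be one of the pairs whose commutator appears in lemma~\ref{lem:repetition}. Fix the values of all blocks except the one on which $P_*$ acts. This fixes every response, sign and question which enters the definition of $F$. Therefore $F$ becomes a constant plus, modulo $2$, the parity of a fixed set of at most $t$ bits of $z$.

The entries of $M$ have degree at most one in the remaining variables. Composing the probabilistic polynomials for $\Phi$ with those of lemma~\ref{lem:parity}, and fixing the randomness, gives a polynomial $f$ with $\Pr[f\neq F]\leq2/N$. Its degree is at most $K=D\sqrt{2t\ln(2N)}$. In characteristic $2$ the parity is linear, and we take $K=D$ instead. By proposition~\ref{prop:probe}, the restriction of $F$ satisfies
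\[
\rk[F,P]\leq\rk[f,P]+2\rk(F-f)\leq\frac K{\Gamma h}+\frac4N=:\eta .
\]
The operator $[F,P_*]$ is the direct sum of these commutators over the values of the other blocks, so $\rk[F,P_*]\leq\eta$.

In either characteristic, $\eta=O(Dh^{-1/2}\log^2h)$, with an absolute implied constant. For large $N$ we have $D\leq h^{1/4}$, so that $\eta=O(h^{-1/4}\log^2h)$. On the other hand, $\delta/(3840\,GG')$ has order $h^{-1/5}/\log^2h$. Hence lemma~\ref{lem:repetition} applies for large $N$, and the probability of success is less than $\delta=h^{-1/10}\leq N^{-1/61}$.
\end{proof}

\paragraph{A note on the attribution of the techniques} \ \newline
Embedding a nonlocal game in the measurement of a graph state goes back to Barrett et al.\ \cite{BCEEP07}, and underlies \cite{BGK18,BGKT20,WKST19}. Lemma~\ref{lem:grid} is a linear-algebraic form of routing in measurement-based computation \cite{RBB03}. The treatment of graph states and reciprocal electrical networks as the same kind of object, composed along their ports, is developed in \cite{CK21,BCC24}. We use this dictionary for one-ports and impedances, tracking the signs by hand since we work with qubits.

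Comparing a space of polynomials with its multiples is the dimension argument of Smolensky \cite{Smo87,Smo93}. The pairing of a set with its complement in lemma~\ref{lem:cell} comes from his lower bound for parity. Approximate relations in the normalised rank are familiar from the theory of linear sofic groups \cite{AP17}. A lower bound proved directly for a search problem, rather than through a decision problem, also appears in \cite{dOH26}.

\section{Applications}
\label{sec:applications}

\subsection{Circuits with modular gates}

\begin{corollary}
\label{cor:circuits}
Fix a prime $p$ and a depth $d$. For all sufficiently large $N$, every circuit of depth $d$ with at most $2^{N^{1/(26d)}}$ AND, OR, NOT and $\mathrm{MOD}_p$ gates solves an instance drawn from $\mathcal D_N$ with probability less than $N^{-1/61}$. This remains true if the circuit receives random advice independent of its input. In particular, 2D HLF is not in $\AC[p]$.
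\end{corollary}

\begin{proof}
By averaging, we may fix the advice. By theorem~\ref{thm:RS}, the circuit has probabilistic degree $O_{p,d}(N^{1/26})$ with error $1/N$. Now apply theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
We have not optimised the exponents. Our method says nothing about moduli with two distinct prime factors, since those circuits have no analogue of theorem~\ref{thm:RS}. It also uses switching networks of growing width, so it does not treat one-dimensional Clifford circuits.
\end{remark}

\subsection{Noisy quantum circuits}

A random Pauli error is \emph{local stochastic of rate $\gamma$} when, for every set $B$ of qubits, it acts nontrivially on all of $B$ with probability at most $\gamma^{|B|}$. We use the following construction of Bravyi, Gosset, K\"onig and Tomamichel.

\begin{theorem}[{\cite[section III]{BGKT20}}]
\label{thm:BGKT}
Take a family of classically controlled Clifford circuits of constant depth on $m$ qubits, with input $b$. There is another such family of constant depth, on $m\cdot\operatorname{polylog}m$ qubits and with the same input, together with a map $\mathrm{Dec}$ of $b$ and its measurement record $\omega$, such that:
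\begin{itemize}
\item each of the $m$ bits of $\mathrm{Dec}(b,\omega)$ depends on $\operatorname{polylog}m$ bits of $(b,\omega)$;
\item under local stochastic noise of rate below a constant threshold, for every $b$, the string $\mathrm{Dec}(b,\omega)$ is a possible outcome of the original ideal circuit with probability at least $0.99$.
\end{itemize}
\end{theorem}

Apply this to the circuit for 2D HLF. The resulting \emph{encoded problem} asks, given $M$, for a string $\omega$ such that $\mathrm{Dec}(M,\omega)$ solves $M$.

\begin{corollary}
The encoded problem is solved on every input, with probability at least $0.99$, by constant-depth Clifford circuits subject to local stochastic noise of small constant rate. For every prime $p$, every depth $d$ and all sufficiently large $N$, the classical circuits of corollary~\ref{cor:circuits} solve it on $\mathcal D_N$ with probability less than $N^{-1/61}$.
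\end{corollary}

\begin{proof}
The first claim is theorem~\ref{thm:BGKT}. Each bit of $\mathrm{Dec}$ is a polynomial of degree $\operatorname{polylog}N$ over $\F_p$. A classical circuit followed by $\mathrm{Dec}$ therefore has probabilistic degree at most $N^{1/26}\operatorname{polylog}N\leq N^{1/25}$, with error $1/N$. Now apply theorem~\ref{thm:main}.
\end{proof}

We do not claim geometric locality for the encoded circuit.

\appendix

\section{Proofs}
\label{app:proofs}

\subsection{Proofs of section~\ref{sec:background}}

\begin{proof}[Proof of lemma~\ref{lem:parity}]
Let $x$ be the input, and choose a uniformly random mask $b\in\{0,1\}^t$. The parity of $x$ is determined by the parity of $b$ and the Hamming weight $w=|x\oplus b|$. Put $\Delta=\sqrt{t\ln(2/\varepsilon)/2}$. By Hoeffding's inequality, $|w-t/2|\leq\Delta$ with probability at least $1-\varepsilon$.

This window consists of at most $2\Delta+1$ consecutive integers. By Newton interpolation and Vandermonde's identity, any integer-valued function on it is an integer combination of the $\binom wi$ with $i\leq2\Delta$. Now $\binom wi$ is the $i$th elementary symmetric polynomial in the bits of $x\oplus b$. For fixed $b$, each of these bits is $x_j$ or $1-x_j$.
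\end{proof}

\subsection{Proofs of section~\ref{sec:networks}}

\begin{proof}[Proof of lemma~\ref{lem:star}]
Suppose that $u_1+u_2+u_3$ is even, as otherwise there is nothing to prove. Let $x=e_o+x_1+x_2+x_3$. On the one-port $\alpha$, the contribution of $x_\alpha$ to $Mx$ is cancelled by that of $e_o$. At $o$, the entry of $Mx$ is $u_1+u_2+u_3\equiv0$. Thus $x\in\ker M$. Counting the three edges at $o$, we find
\[
q_M(x)\equiv\sum_\alpha(u_\alpha+2\sigma_\alpha)+2\sum_\alpha u_\alpha\equiv\sum_\alpha u_\alpha+2\sum_\alpha\sigma_\alpha\pmod 4 .
\]
Since $q_M(x)\equiv2\,z\cdot x$, this is the winning condition.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem:grid}]
Include every horizontal edge. The vertical edges and diagonal entries in column $j$ form a symmetric tridiagonal matrix $B_j$, which we choose as follows:
\[
B_{3i-2}=B_{3i-1}=B_{3i}=J_i,\qquad B_{3\Lambda+1}=0,\qquad B_{3\Lambda+2}=\operatorname{diag}(\psi).
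\]
The root is the first vertex of the first column. Write $x^j\in\F_2^W$ for the part of $x$ in column $j$, and put $x^0=e_1$ and $x^{3\Lambda+3}=0$. The equation $Mx=e_\rho$ becomes
\[
x^{j-1}+B_jx^j+x^{j+1}=0\qquad(1\leq j\leq3\Lambda+2).
\]
Since $J^2=1$ for a layer $J$, three steps of this recurrence with matrix $J$ produce the sequence
\[
a,\quad b,\quad a+Jb,\quad Ja,\quad Jb .
\]
Start from $x^1=\psi(r)e_1$. Then $(x^{3\Lambda},x^{3\Lambda+1})=(e_r,\psi(r)e_r)$, and the next equation gives $x^{3\Lambda+2}=e_r$. The last equation reads $\psi(r)e_r+\psi(r)e_r=0$, so it holds. The impedance is $\psi(r)$, and each column has weight at most two.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:pointer}]
Use $n^2$ rows, labelled by the states $(r,s)\in\Sigma^2$, with $(0,0)$ in the first row. For each step $i$, and each $j=1,\dots,k$ in turn, do the following.

First rearrange the rows, together with their labels, so that $(r,s)$ is adjacent to $(r,s+e_j)$ for all $r$ and $s$. This fixed permutation takes at most $n^2$ layers, by odd--even transposition sorting \cite[\S5.3.4]{Knu98}. Then apply $L$ layers while leaving the labels in place. The $l$th of these exchanges the rows labelled $(r,s)$ and $(r,s+e_j)$ exactly when $\xi_{(i,r),j,l}=1$. Its entries are $0$, variables and negated variables.

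After these $k$ phases, the state $(r,s)$ has been sent to $(r,s+y_{(i,r)})$. Exchanging the two coordinates of every label completes step $i$, at no cost. In total we have used at most $hk(n^2+L)\leq2hkL$ layers. Apply lemma~\ref{lem:grid}, where $\psi$ takes the value $\varphi(r)$ on the row whose final label is $(r,s)$.
\end{proof}

\subsection{Proofs of section~\ref{sec:rank}}

We first construct the probe. Given a vector space graded by an integer \emph{height}, say that an operator has \emph{propagation at most $K$} when it maps height $\ell$ into the sum of the heights in $[\ell-K,\ell+K]$. Propagation is subadditive under composition.

Choose $n$ distinct points of $\K$, indexed by $\Sigma$. Let $C\subset\K^\Sigma$ be the space of evaluations of univariate polynomials of degree less than $n/2$. By interpolation, the restriction $C\to\K^B$ has rank $\min(|B|,n/2)$ for every $B\subseteq\Sigma$. Writing $x_+=\max(x,0)$, and viewing $\K^B$ as the functions supported on $B$, it follows that
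\begin{equation}
\label{eq:mds}
\dim\ker(C\to\K^B)=(n/2-|B|)_+,\qquad \dim(C\cap\K^B)=(|B|-n/2)_+ .
\end{equation}
Fix a complement $C'$ of $C$, with projections $\pi$ onto $C$ and $\pi'$ onto $C'$.

Let $V_\nu$ be the space of functions of the variables of a cell $\nu$. We identify $\K^\Sigma$ with the subspace of functions of its value $y_\nu$.

\begin{lemma}
\label{lem:cell}
There is a family $\mathcal X\subset V_\nu$, with an integer \emph{gap} $g(\chi)\in[1,\Gamma]$ for each $\chi\in\mathcal X$, such that:
\begin{enumerate}[label=(\alph*)]
\item $V_\nu=\bigoplus_{\chi\in\mathcal X}\chi\,\K^\Sigma$, and each summand has dimension $n$;
\item at most a quarter of the $\chi\in\mathcal X$ have $g(\chi)<\Gamma$;
\item if $\chi C$ has height $-g(\chi)$ and $\chi C'$ has height $g(\chi)$, then multiplication by each variable has propagation at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
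In characteristic $2$, let $\mathcal X$ consist of the indicators of the assignments to the variables $\xi_{\nu,j,l}$ with $l<L$, and let every gap be $1=\Gamma$. Claims (a) and (b) are immediate. Claim (c) holds because the only heights are $\pm1$.

In any other characteristic, call $S\subseteq\{1,\dots,L\}$ \emph{small} if $|S|<L/2$. For small sets $S_1,\dots,S_k$, put
\[
\chi=\prod_j\prod_{l\in S_j}(-1)^{\xi_{\nu,j,l}},\qquad g(\chi)=\min\big(\Gamma,\;L-2|S_1|,\;\dots,\;L-2|S_k|\big).
\]
The characters of the Boolean cube form a basis of $V_\nu$. Multiplying by $(-1)^{(y_\nu)_j}$ replaces $S_j$ by its complement. As $L$ is odd, exactly one of a set and its complement is small. This proves (a).

For uniform $\chi$, the number $L-2|S_j|$ is distributed as $|L-2X|$, where $X$ is binomial with parameters $L$ and $1/2$. There are at most $\Gamma$ odd integers strictly between $-\Gamma$ and $\Gamma$, and $L-2X$ takes each value with probability at most $1/\sqrt L$. Hence $\Pr[g<\Gamma]\leq k\Gamma/\sqrt L\leq1/4$, which is (b).

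For (c), it suffices to consider multiplication by $(-1)^{\xi_{\nu,j,l}}=1-2\xi_{\nu,j,l}$. This replaces $S_j$ by $S_j\mathbin{\triangle}\{l\}$. If that set is small, then $\chi C$ and $\chi C'$ are sent to $\tilde\chi C$ and $\tilde\chi C'$ for some $\tilde\chi\in\mathcal X$ with $|g(\chi)-g(\tilde\chi)|\leq2$. Otherwise, both $S_j$ and the complement of $S_j\mathbin{\triangle}\{l\}$ have size $(L-1)/2$. Then $\chi\K^\Sigma$ is sent to some $\tilde\chi\K^\Sigma$ with $g(\chi)=g(\tilde\chi)=1$, and all of the heights involved are $\pm1$.
\end{proof}

Grade $\K^\Xi=\bigotimes_\nu V_\nu$ by adding the heights of the cells. By (c), a polynomial of degree at most $K$ has propagation at most $2K$. Let $\Pi_m$ be the projection onto the heights greater than $m$, along the remaining heights, and put
\[
H=2\Gamma h .
\]

\begin{lemma}
\label{lem:crossing}
The pointer function has propagation at most $H$, and
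\[
\sum_{m\in\Z}\rk\big(\Pi_m\,u\,(1-\Pi_m)\big)\geq H/4 .
\]
\end{lemma}

\begin{proof}
Choose $\chi_\nu\in\mathcal X$ for every cell, and write $g_\nu=g(\chi_\nu)$. The corresponding summand of $\K^\Xi$ is a copy of $U=\bigotimes_\nu\K^\Sigma$, and it is preserved by $u$ and by every $\Pi_m$. We work in one such summand, and average over the choices at the end.

A \emph{pattern} assigns one of $C$ and $C'$ to each cell, and $U$ is the direct sum of the corresponding tensor products, which all have the same dimension. The \emph{weight} of a pattern is the number of cells assigned $C'$. Both weight and height are functions of the pattern.

\medskip\noindent\emph{Step 1: the leading part.}
Let $d_a$ be multiplication by the indicator $\ind_a\in\K^\Sigma$ of $a\in\Sigma$. A superscript will indicate the cell on which an operator acts. Expanding over the values read by the pointer gives
\[
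u=\sum_{a_1,\dots,a_h\in\Sigma}\varphi(r_{h+1})\prod_{i=1}^h d_{a_i}^{(i,r_i)},
\]
where $(r_1,s_1)=(0,0)$ and $(r_{i+1},s_{i+1})=(s_i+a_i,r_i)$. Each term acts on $h$ distinct cells. Therefore $u$ has propagation at most $H$, and it raises the weight by at most $h$. The part $u^\uparrow$ which raises the weight by exactly $h$ is obtained by replacing each $d_a$ by $\pi'd_a\pi$.

We claim that, on $U$,
\begin{equation}
\label{eq:leading}
\rank\big(\Pi_m\,u\,(1-\Pi_m)\big)\geq\rank\big(\Pi_m\,u^\uparrow(1-\Pi_m)\big).
\end{equation}
The projections preserve weight, so the operator on the right is the part of the operator on the left which raises the weight by $h$. In each weight, choose a complement to the kernel of the operator on the right. The operator on the left is injective on the sum of these complements, as one sees by looking at the component of greatest weight. This proves \eqref{eq:leading}.

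\medskip\noindent\emph{Step 2: summing over the cuts.}
Let $\mathcal U=U\otimes\K[\tau]/(\tau^H)$. All dimensions below are taken over $\K$. Define operators on $\mathcal U$ by $R_{h+1,r,s}=\varphi(r)\cdot\mathrm{id}$ and
\begin{equation}
\label{eq:recursion}
R_{i,r,s}=\tau^{2(\Gamma-g_{(i,r)})}\sum_{a\in\Sigma}(\pi'd_a\pi)^{(i,r)}\,R_{i+1,s+a,r}.
\end{equation}
Moving a cell $\nu$ from $C$ to $C'$ raises the height by $2g_\nu$. Hence $R=R_{1,0,0}$ equals $\sum_e\tau^{H-e}u^\uparrow_e$, where $u^\uparrow_e$ is the part of $u^\uparrow$ which raises the height by $e$, and $0<e\leq H$.

If $f\in U$ has height $\ell$ and $0\leq j<H$, give $\tau^jf$ the degree $\ell+j$. Then $R$ is homogeneous of degree $H$. Deleting the powers of $\tau$ identifies the degree $m$ part of $\mathcal U$ with the sum of the heights in $(m-H,m]$. Under this identification, $R$ restricts to the block of $u^\uparrow$ from the heights in $(m-H,m]$ to the heights in $(m,m+H]$. Since $u^\uparrow$ raises the height by at most $H$, this block has the same rank as $\Pi_mu^\uparrow(1-\Pi_m)$. Therefore
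\begin{equation}
\label{eq:image}
\sum_m\rank\big(\Pi_m\,u^\uparrow(1-\Pi_m)\big)=\dim\im R .
\end{equation}

\medskip\noindent\emph{Step 3: bounding the kernel.}
For $i\leq h$, the operator $R_{i,r,s}$ vanishes on the half of $\mathcal U$ where the cell $(i,r)$ lies in $C'$, and its image is contained in that half. Let $\kappa_{i,r,s}$ be the dimension of its kernel on the other half, divided by $\dim\mathcal U$. Put $\lambda_\nu=(1-g_\nu/\Gamma)/(2h)$. On either half, multiplication by $\tau^{2(\Gamma-g_\nu)}$ has a kernel of dimension $\lambda_\nu\dim\mathcal U$.

For $i=h$, the sum in \eqref{eq:recursion} is the map $C\to C'$ given by $f\mapsto\pi'(\varphi_sf)$, where $\varphi_s(a)=\varphi(s+a)$. This map is injective. Indeed, if $f$ and $\varphi_sf$ both lie in $C$, then $\varphi_sf$ and $(1-\varphi_s)f$ are elements of $C$ with supports of size at most $n/2$, so both vanish by \eqref{eq:mds}. Thus
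\begin{equation}
\label{eq:base}
\kappa_{h,r,s}\leq\lambda_{(h,r)} .
\end{equation}

Now let $i<h$. Write $\mathcal U=\K^\Sigma\otimes\mathcal W$, where the first factor is the cell $(i,r)$. For $a\in\Sigma$, split $\mathcal W=\mathcal W_a\oplus\mathcal W'_a$ according to whether the cell $(i+1,s+a)$ lies in $C$ or in $C'$. These $n$ cells are distinct. On $C\otimes\mathcal W$, the sum in \eqref{eq:recursion} is the composite
\[
C\otimes\mathcal W\xrightarrow{\ A\ }\bigoplus_a\mathcal W_a\xrightarrow{\ \bigoplus_aR_{i+1,s+a,r}\ }\bigoplus_a\mathcal W'_a\xrightarrow{\ A'\ }C'\otimes\mathcal W,
\]
where
\[
A(f\otimes w)=\big(f(a)\,\pi^{(i+1,s+a)}w\big)_a,\qquad A'\big((w_a)_a\big)=\sum_a\pi'(\ind_a)\otimes w_a .
\]

Decompose $\mathcal W$ according to the pattern on these $n$ cells, and let $B$ be the set of $a$ for which $(i+1,s+a)$ is assigned $C$. On this summand, $A$ is the restriction $C\to\K^B$ tensored with an identity. Likewise, $A'$ is $\pi':\K^{\Sigma\setminus B}\to C'$ tensored with an identity. By \eqref{eq:mds}, each of these two maps on the first factor has a kernel of dimension $(n/2-|B|)_+$. Averaging over the patterns makes $B$ a uniformly random subset of $\Sigma$, and
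\[
\mathbb E\,(n/2-|B|)_+=\tfrac12\,\mathbb E\,\big||B|-n/2\big|\leq\sqrt n/4 .
\]
Since $\dim\mathcal U=n\dim\mathcal W$, the kernels of $A$ and $A'$ each have dimension at most $\dim\mathcal U/(4\sqrt n)$. The kernel of the middle map has dimension $\sum_a\kappa_{i+1,s+a,r}\dim\mathcal W$. Dimensions of kernels are subadditive under composition, so
\begin{equation}
\label{eq:step}
\kappa_{i,r,s}\leq\frac1n\sum_a\kappa_{i+1,s+a,r}+\frac1{2\sqrt n}+\lambda_{(i,r)} .
\end{equation}

\medskip\noindent\emph{Step 4: averaging.}
Choose the $\chi_\nu$ uniformly. Lemma~\ref{lem:cell}(b) gives $\mathbb E\lambda_\nu\leq1/(8h)$. By \eqref{eq:base} and \eqref{eq:step}, and since $\sqrt n\geq4h$,
\[
\mathbb E\,\kappa_{1,0,0}\leq\frac h{2\sqrt n}+\frac18\leq\frac14 .
\]
Finally, $\dim\im R=(\tfrac12-\kappa_{1,0,0})\,H\dim U$. Combining this with \eqref{eq:leading} and \eqref{eq:image}, and averaging over the summands, proves the lemma.
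\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:probe}]
The space $\K^\Omega$ is a direct sum of copies of $\K^\Xi$, one for each residue $\mu$ modulo $4\Gamma h=2H$. On the copy $\mu$, let $P$ act as
\[
P^{(\mu)}=\sum_{m\equiv\mu}\Pi_m ,
\]
where $m$ is restricted to a finite interval containing all of the heights. For any operator $f$,
\begin{equation}
\label{eq:commutator}
[f,\Pi_m]=(1-\Pi_m)f\,\Pi_m-\Pi_mf(1-\Pi_m).
\end{equation}
If $f$ has propagation at most $K'$, then this commutator vanishes outside the heights in $(m-K',m+K']$, and its image lies within them.

For (ii), take $K'=2K$, where we may assume that $K$ is an integer. Each height lies in $4K$ of these windows, so $\sum_m\rk[f,\Pi_m]\leq4K$. Averaging over $\mu$ gives $\rk[f,P]\leq4K/(2H)=K/(\Gamma h)$.

For (i), take $K'=H$. The windows with $m\equiv\mu$ are disjoint, so $[u,P^{(\mu)}]$ is the direct sum of the $[u,\Pi_m]$ with $m\equiv\mu$. By \eqref{eq:commutator}, each of these has rank at least that of $\Pi_mu(1-\Pi_m)$. Averaging over $\mu$ and applying lemma~\ref{lem:crossing} gives $\rk[u,P]\geq(H/4)/(2H)=1/8$.
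\end{proof}

\begin{proof}[Proof of lemma~\ref{lem:game}]
For a player $\alpha$, a function $s_\alpha:\{0,1\}\to\{0,1\}$ and a question $b$, put
\[
F_\alpha^b=\ind[\,u_\alpha=b\text{ and }a_\alpha=s_\alpha(b)\,].
\]
Splitting both indicators in \eqref{eq:T} according to the answer, we see that $T_1T_2T_3w$ is the sum, over the $64$ triples $s=(s_1,s_2,s_3)$, of
\[
Z_s=\big(F_1^vP_1F_1^{1-v}\big)\big(F_2^vP_2F_2^{1-v}\big)\big(F_3^vP_3F_3^{1-v}\big)\,w .
\]
Fix $s$, and choose questions $(b_1,b_2,b_3)$ on which the answers $s_\alpha(b_\alpha)$ lose. Regard $Z_s$ as a concatenation of four words, namely the three brackets and $w$. Interleave them, preserving the order within each word, so that $F_1^{b_1}$, $F_2^{b_2}$, $F_3^{b_3}$ and $w$ become consecutive. The product of these four is a function supported where $w=1$ and the answers lose. So the interleaved product has normalised rank at most the probability of this event.

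The interleaving can be reached by exchanging adjacent letters from different words, with each pair exchanged at most once. An exchange alters the product by an operator whose rank is at most that of the commutator of the pair. Functions commute with each other, and so do the probes of different blocks. For $\alpha\neq\beta$, the function $u_\alpha$ commutes with $P_\beta$, and $F_\alpha^b$ is a function of $u_\alpha$ times $a_\alpha$ or $1-a_\alpha$. Hence $\rk[F_\alpha^b,P_\beta]\leq\eta$. There are twelve such pairs, and three pairs $(w,P_\beta)$. Therefore
\[
\rk Z_s\leq\Pr[\,w=1\text{ and the answers lose}\,]+12\eta+3\eta' .
\]
Summing over $s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem:repetition}]
For a set $I$ of games, put $w_I=\prod_{c\in I}\win_c$ and $f(I)=\Pr[w_I=1]$. Suppose, for a contradiction, that all games are won with probability at least $\delta$. Then $f(I)\geq\delta$ for every $I$.

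Let $Z_c=T_{c,1}T_{c,2}T_{c,3}$, so that $\rk Z_c\geq2^{-12}$ by \eqref{eq:T}. For $c\notin I$, we have $\rk[w_I,P_{c,\beta}]\leq G\eta$. Lemma~\ref{lem:game} therefore gives
\begin{equation}
\label{eq:decrement}
\rk(Z_cw_I)\leq64\big(f(I)-f(I\cup\{c\})+15G\eta\big).
\end{equation}

Suppose that $|I|\leq G-G'$, and choose a set $J$ of $G'$ games outside $I$. The operators $Z_c$ act on different tensor factors. Hence the common kernel of the $Z_c$ with $c\in J$ has normalised dimension at most $(1-2^{-12})^{G'}\leq\delta/2$. The image of $w_I$ has normalised dimension $f(I)\geq\delta$. It follows that
\[
\sum_{c\in J}\rk(Z_cw_I)\geq\delta/2 .
\]
So some $c\in J$ has $\rk(Z_cw_I)\geq\delta/(2G')$. By \eqref{eq:decrement} and the bound on $\eta$,
\[
f(I)-f(I\cup\{c\})\geq\frac\delta{128\,G'}-15G\eta\geq\frac\delta{256\,G'} .
\]
Starting from the empty set, we can enlarge $I$ in this way $G-G'+1>256\,G'/\delta$ times. The probability $f(I)$ then falls by more than $1$, which is impossible.
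\end{proof}

\end{document}
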